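# Non-uniqueness for the 3D compressible Navier–Stokes equations from smooth data: beyond the implosion time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that smooth initial data need not determine a finite-energy weak solution of the unforced compressible Navier–Stokes equations on $\mathbb T^3$ with classical viscosity. The adiabatic exponent is close to $1$ and lies outside the exceptional set of Merle, Raphaël, Rodnianski and Szeftel. We construct a $C^\infty$ solution without vacuum that implodes in finite time and then has infinitely many continuations satisfying the energy equality at almost every time. All of them have density bounded from below and velocity in $C_tH^1_x$.

The main observation is that the state left by the implosion is a hypersonic inflow. Stopping this inflow releases more energy than the required Reynolds stress costs. A convex integration scheme in the energy class then replaces that stress by the motion of small dense droplets.

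**Keywords.** Compressible Navier–Stokes equations; Non-uniqueness; Smooth initial data; Implosion; Energy inequality; Convex integration.

## 1. Introduction and main results

### 1.1. Background

We study the isentropic compressible Navier–Stokes equations on $\mathbb T^3=[-\pi,\pi]^3$,
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=\operatorname{div}\mathbb S(u). \tag{1.1}
$$
Here $P(\rho)=\rho^\gamma/\gamma$ with $\gamma>1$, and
$$
\mathbb S(u)=\nu^s\big(\nabla u+\nabla u^{T}-\tfrac23\operatorname{div}u\,\mathbb I\big)+\nu^b\operatorname{div}u\,\mathbb I,\qquad \nu^s>0,\quad \nu^b+\tfrac13\nu^s\ge0 .
$$
The energy and the dissipation are
$$
E=\int_{\mathbb T^3}\Big(\frac12\rho|u|^2+\frac{P(\rho)}{\gamma-1}\Big)dx,\qquad 
\mathcal D(u)=\int_{\mathbb T^3}\Big(\nu^s|\nabla u|^2+(\nu^b+\tfrac13\nu^s)|\operatorname{div}u|^2\Big)dx .
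$$

Global weak solutions with the energy inequality were constructed by Lions [21], and by Feireisl–Novotný–Petzeltová [14] for $\gamma>3/2$. Recent preprints lower the exponent to $\gamma>4/3$ on the torus [17] and to $\gamma>9/8$ in $\mathbb R^3$ [22]. The energy inequality also underlies the weak–strong uniqueness theorems [13, 15].

Classical solutions can break down. Merle–Raphaël–Rodnianski–Szeftel [24, 25] found smooth solutions whose density becomes infinite in finite time. See also Buckmaster–Cao-Labora–Gómez-Serrano [3] and, on the torus, Cao-Labora–Gómez-Serrano–Shi–Staffilani [5].

Earlier non-uniqueness results for viscous compressible flows are of two kinds.

The first kind uses convex integration, following De Lellis–Székelyhidi [10, 11] and Buckmaster–Vicol [4]. Y. Li–Qu–Zeng–D. Zhang [20] treated the hypo-viscous version of (1.1). H. Li–Qu–Zeng–M. Zhang [19] reached classical and hyper-viscosity for the compressible Oldroyd-type model, where the elastic stress compensates for the rigidity of the pressure. The preprint [26] concerns (1.1) started from rest. In these works the data are smooth, but the solutions are not required to satisfy the energy inequality.

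The second kind keeps the energy inequality and uses singular data. Do–Khai [12] obtain distinct finite-energy solutions of (1.1) from data that are singular along a circle or a line. For incompressible flows, compare [1], where the force is singular, and [18], where the datum is.

These results leave a basic question open.

> *Does a smooth datum with positive density determine a unique solution of the unforced system (1.1) among the weak solutions that satisfy the energy inequality?*

We show that the answer is no.

### 1.2. Main results

**Definition 1.1** (Finite-energy weak solutions). A pair $(\rho,u)$ is a finite-energy weak solution of (1.1) on $[0,T]$ if:

* $\rho\ge0$, $\rho\in L^\infty_tL^\gamma_x$, $\sqrt\rho\,u\in L^\infty_tL^2_x$ and $u\in L^2_tH^1_x$;
* (1.1) holds in distributions on $[0,T)\times\mathbb T^3$ with the given initial data, and so does
$$\partial_tB(\rho)+\operatorname{div}(B(\rho)u)+(\rho B'(\rho)-B(\rho))\operatorname{div}u=0$$
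for every $B\in C^1([0,\infty))$ whose derivative has compact support;
* $E(t)+\int_s^t\mathcal D(u)\le E(s)$ for $s=0$ and for almost every $s>0$, and for all $t\in[s,T]$.

We call $\gamma\in(1,5/3)$ *admissible* if it satisfies the non-degeneracy condition $S_\infty(3,\frac2{\gamma-1})\ne0$ of [24, Section 1]. Under this condition smooth imploding Euler profiles exist (Proposition 2.2). In [24] the function $S_\infty$ is proved to be analytic, and a numerical evaluation of an explicit series shows that it is not identically zero. Hence the exponents that are not admissible form a discrete subset of $(1,5/3)$. The blow-up theorem of [25] rests on the same fact. We use no other numerical input.

**Theorem 1.2.** *There is $\gamma_0>1$ such that the following holds for every admissible $\gamma<\gamma_0$ and all viscosities as above. There exist $0<T_*<T$, $c_*>0$, and a $C^\infty$ solution of (1.1) on $[0,T_*)\times\mathbb T^3$ with positive density and with $\rho(t,0)\to\infty$ as $t\uparrow T_*$. Let $E_{\rm in}$ be its initial energy, and let $e\in C^1([0,T])$ be any non-increasing function with*
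$$E_{\rm in}-c_*(t-T_*)_+^2\le e(t)\le E_{\rm in}.$$
*Then there are infinitely many finite-energy weak solutions on $[0,T]$ with the following properties.*

*(i) Continuation: they coincide with the smooth solution on $[0,T_*)$.*

*(ii) Regularity: $\rho\in C([0,T];L^\gamma)$, $u\in C([0,T];H^1)$ and $\operatorname{ess\,inf}\rho>0$.*

*(iii) Energy: $E(t)+\int_0^t\mathcal D(u)\le e(t)$ for all $t$, with equality for almost every $t$.*

Particular choices of $e$ answer the question above.

**Theorem 1.3** (Non-uniqueness from smooth data). *For every admissible $\gamma<\gamma_0$ there are $T>0$ and a $C^\infty$ datum with positive density for which (1.1) has uncountably many finite-energy weak solutions on $[0,T]$. Infinitely many of them satisfy the energy equality*
$$E(t)+\int_0^t\mathcal D(u)=E(0)\quad\text{for almost every }t\in[0,T].$$

**Comments on main results.**

(i) **Smooth data and the energy inequality together.** To our knowledge, Theorem 1.3 is the first non-uniqueness result for (1.1) that has both. There is no force, boundary or vacuum. The singularity at which uniqueness is lost is created by the flow itself.

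(ii) **Relation to [19].** System (1.1) is the Oldroyd-type model of [19] with classical viscosity and zero elastic field. The elastic cancellation used there is therefore unavailable, and every error has to be absorbed by a stress of one sign.

(iii) **Limitations.** The number $\gamma_0$ is not explicit, and the proof gives $\gamma_0\le1+\frac1{400}$. In view of the compactness theory in [22], an iteration like ours should not be expected for $\gamma>9/8$. The solutions are constructed on a finite interval containing $T_*$. We do not claim a local energy inequality.

**New ingredients.** Letting a regular flow focus into a datum suited to convex integration is the strategy of [8, 9] for the Euler equations. There the datum is a jump discontinuity. For a viscous fluid we need two new constructions.

The first is a continuation of the implosion with a strict energy surplus (Section 6). For $\gamma$ near $1$, the state at time $T_*$ flows towards the origin with a large Mach number. We stop it with an additional self-similar pressure. The work done against this pressure exceeds the energy needed to produce it, so the iteration can start without an energy jump.

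The second is an iteration in the energy class (Sections 3 and 4). A single dense droplet oscillates rapidly and visits many sites in turn. It carries kinetic energy of order one and dissipates very little. Its large pressure has the wrong sign, and we dominate it by an explicit divergence-free tensor that travels with the droplet.

Several tools come from earlier work. Positive definite Reynolds stresses whose trace counts as energy appear in [6, 10]. Temporal correctors come from [4, 7]. Averaging the stress of a moving concentrated object in time is an idea of [2]. The blow-up argument in Section 5 follows the scheme of [3, 5, 25]. We include it because we need derivative bounds on the final state.

**Organization.** Section 2 states the main iteration and its initial step. Sections 3 and 4 prove the iteration. Section 5 constructs the implosion, and Section 6 continues it as a relaxed solution. Section 7 proves the main results.

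**Notations.** We write $m=\rho u$ and $\mathcal Lu=\operatorname{div}\mathbb S(u)$. The relation $A\approx B$ means $A\lesssim B\lesssim A$. We fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix $\phi(y)=c\exp(-1/(1-|y|^2))\mathbf 1_{|y|<1}$ with $\int\phi=1$, and put $\phi_\varrho=\varrho^{-3}\phi(\cdot/\varrho)$. Auxiliary symbols are local to Sections 3–4, Section 5 and Section 6 respectively.

## 2. Main iteration and initial step

### 2.1. Main iteration

Put $\mathbb F(\rho,m)=\rho^{-1}m\otimes m+P(\rho)\mathbb I-\mathbb S(m/\rho)$. A *relaxed solution* on $(0,T_1]$ is a triple $(\rho,m,R)$ on $(0,T_1]\times\mathbb T^3$ such that $\rho,m\in C^2$, $R\in C^1$, $\rho>0$, $R$ is symmetric and **positive definite**, and
$$
\partial_t\rho+\operatorname{div}m=0,\qquad \partial_tm+\operatorname{div}\big(\mathbb F(\rho,m)+R\big)=0. \tag{2.1}
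$$
Testing with $u$ gives
$$
\frac{dE}{dt}+\mathcal D(u)=\int R:\nabla u\,dx. \tag{2.2}
$$
The total energy of a relaxed solution is
$$
\mathcal E(t)=E(t)+\frac12\int\operatorname{tr}R\,dx+\int_0^t\mathcal D(u).
$$

**Theorem 2.1** (Main iteration). *Let $1<\gamma\le1+\frac1{400}$. Let $(\rho,m,R)$ be a relaxed solution, $J\subset(0,T_1)$ a compact interval, and $\varepsilon>0$. There is a relaxed solution $(\rho',m',R')$, equal to $(\rho,m,R)$ for $t\notin J$, such that for every $t\in J$*
$$
\|\rho'-\rho\|_{L^\gamma}+\|m'-m\|_{L^1}+\|u'-u\|_{H^1}\le\varepsilon,\qquad \rho'\ge\rho-\varepsilon, \tag{2.3}
$$
$$
\Big|E'-E+\frac12\int\operatorname{tr}(R'-R)\,dx\Big|\le\varepsilon,\qquad 
\big\|\sqrt{\rho'}u'-\sqrt\rho\,u\big\|_{L^2}^2\le\int\operatorname{tr}R\,dx. \tag{2.4}
$$
*Here $E'$ is the energy of $(\rho',m')$. Moreover,*
$$
\int_J(E'-E)\,dt\ge\frac1{30}\int_J\int\operatorname{tr}R\,dx\,dt. \tag{2.5}
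$$

### 2.2. Initial step

Let $\alpha=(\gamma-1)/2$ and $\ell=1/\alpha$. The sound speed is $c=\rho^\alpha$, and we set $\sigma=c/\alpha$. We use the following result from [24, Section 1], in the form given in [5, (1.9)–(1.13)]. The angular inequality in (2.7) is proved in [5].

**Proposition 2.2** (Euler profiles). *Let $\gamma$ be admissible. There are exponents $r<r_+:=1+2(1+\sqrt\ell)^{-2}$, arbitrarily close to $r_+$, and smooth radial profiles $\bar V=(\bar U,\bar S)$ on $\mathbb R^3$ such that*
$$(u,\sigma)=V_E(t,x):=r^{-1}|t|^{1/r-1}\bar V(x/|t|^{1/r})$$
*solves the Euler equations for $t<0$. With $\xi=|y|$ and $\bar U=U(\xi)y/\xi$,*
$$
|\nabla^j\bar V|\lesssim_j\langle y\rangle^{1-r-j}\quad(j\ge0),\qquad \bar S\gtrsim\langle y\rangle^{1-r}, \tag{2.6}
$$
$$
1+\min\{\partial_\xi U,\,U/\xi\}-\alpha|\partial_\xi\bar S|\ge\eta_0\quad\text{for some }\eta_0\in(0,1). \tag{2.7}
$$

We fix such an $r$ with $r_+-r\le\ell^{-2}$, and define
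$$
b=\ell(r-1),\quad \delta=b+r-2,\quad k=5-b-2r,\quad \kappa=\frac kr,\quad \beta=\frac14,\quad p=\frac98 .
$$
Then $b<2$. As $\gamma\downarrow1$ we have $b\to2$ and $r,\delta,k,\kappa\to1$. We take $\gamma_0\le1+\frac1{400}$ so close to $1$ that
$$
1<r<\tfrac32,\qquad k>0,\qquad \delta\ge2\beta,\qquad 0<rp-k<\beta. \tag{2.8}
$$
It will be decreased again in Lemmas 2.3 and 6.1. The distance to the singular point is measured by
$$
\mu(t,x)=\Big(|t|^{2/r}+\sum_i(2-2\cos x_i)\Big)^{1/2}\approx|t|^{1/r}+|x|.
$$
For fields with the scaling of $V_E$, the viscous term is smaller than the Euler terms by the factor $\mu^\delta$.

By (2.6) and the Euler equations, $V_E$ extends smoothly to $t=0$ for $x\neq0$. Its trace is radial and homogeneous, so it has the form
$$
\rho^H_*=c_1^\ell|x|^{-b},\qquad u^H_*=-u_1|x|^{-r}x,\qquad c_1>0 .
$$

**Lemma 2.3** (Hypersonic inflow). *For $\gamma$ close to $1$ we have $u_1>0$ and $c_1/u_1\le2(1+r-b)$. In particular $c_1/u_1\to0$ as $\gamma\downarrow1$.*

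In the next two propositions $\gamma<\gamma_0$ is admissible, and the blow-up time is shifted to $t=0$.

**Proposition 2.4** (Implosion and its final state). *There is a smooth solution of (1.1) on some $[-T_*,0)\times\mathbb T^3$ with $\rho\approx\mu^{-b}$. As $t\uparrow0$,*
$$
(\rho,m,u,E)\to(\rho_*,m_*,u_*,E_*)\quad\text{in }L^\gamma\times L^1\times H^1\times\mathbb R, \tag{2.9}
$$
*where $m_*=\rho_*u_*$ and $E_*$ is the energy of $(\rho_*,u_*)$. The limit is $C^{10}$ away from the origin, and $\rho_*\approx|x|^{-b}$. For $j\le10$ and $0<|x|\le3$,*
$$
|\nabla^j(\rho_*-\rho_*^H)|\lesssim|x|^{-b+\beta-j},\qquad |\nabla^j(u_*-u_*^H)|\lesssim|x|^{1-r+\beta-j}. \tag{2.10}
$$

**Proposition 2.5** (Continuation with an energy surplus). *There are $T_1\in(0,1]$, $c_*>0$ and a relaxed solution on $(0,T_1]$ such that $\inf\rho>0$, (2.9) holds as $t\downarrow0$, and*
$$\mathcal E(t)\le E_*-2c_*t^\kappa\qquad(0<t\le T_1).$$

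## 3. Perturbations

In Sections 3 and 4, $(\rho,m,R)$ and $J$ are fixed and $\lambda$ is a large integer. Constants may depend on $(\rho,m,R,J)$ but not on $\lambda$. The symbol $o(1)$ denotes a quantity that tends to zero uniformly on $J\times\mathbb T^3$ as $\lambda\to\infty$. We write $A\lessapprox B$ for $A\le C(\log\lambda)^CB$. Set
$$
d=\lambda^{-2},\qquad \varrho_0=\lambda^{-83},\qquad N=\lambda^{28},\qquad D(t)=\int\operatorname{tr}R(t,x)\,dx .
$$

### 3.1. Spatial building blocks

The first lemma selects the sites visited by the droplet and its directions of motion.

**Lemma 3.1** (Geometric lemma). *For each $t\in J$ there are $(x_j,\xi_j)\in\mathbb T^3\times\mathbb S^2$, $1\le j\le N$, such that, uniformly in $x$ and in $|\vartheta|\le1$,*
$$
\frac{D(t)}N\sum_j\phi_d\Big(x-x_j-\frac{\vartheta\xi_j}\lambda\Big)\xi_j\otimes\xi_j=R(t,x)+o(1),\qquad 
\frac1N\sum_j\phi_{3d}\Big(x-x_j-\frac{\vartheta\xi_j}\lambda\Big)\lesssim1 .
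$$

*Proof.* Let $v_1,v_2,v_3$ be the columns of $R(t)^{1/2}$. They are $C^1$ and nowhere zero, and $R=\sum_i v_i\otimes v_i$. Draw $N$ independent samples $(x_j,i_j)$ from the probability measure $|v_i(y)|^2dy/D(t)$ on $\mathbb T^3\times\{1,2,3\}$. Let $\xi_j$ be the direction of $v_{i_j}(x_j)$.

The maps $y\mapsto y+\vartheta v_i(y)/(\lambda|v_i(y)|)$ are diffeomorphisms at $C^1$ distance $O(\lambda^{-1})$ from the identity. By a change of variables, the two sums have expectations $R+O(\lambda^{-1})$ and $\operatorname{tr}R/D+O(\lambda^{-1})$.

As a function of $(x,\vartheta)\in\mathbb T^3\times(-1,1)$, each summand has $H^3$ norm $O(d^{-6})$. Hence the variances of the two averages in $H^3$ are $O(d^{-12}/N)=O(\lambda^{-4})$. Since $H^3\subset C^0$ in four dimensions, some sample has both properties. ∎

The second lemma provides the tensor that shields the droplet.

**Lemma 3.2.** *For $\varrho_0\le\varrho\le d$ there is a smooth symmetric tensor $H_\varrho(y)$, supported in $|y|\le2d$ and smooth in $\varrho$, such that $\operatorname{div}H_\varrho=0$, $\int\operatorname{tr}H_\varrho=0$ and*
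$$
H_\varrho+C_0\,d\log\lambda\;\phi_{3d}\,\mathbb I\ \ge\ \frac{\mathbf 1_{|y|\le d}}{|y|^2+\varrho^2}\,\mathbb I .
$$
*The constant $C_0$ is absolute.*

*Proof.* Let $s=|y|$, $G(s)=\chi(s/d)\log(1+s^2/\varrho^2)$ and $Z=G(s)y/s^2$. Then $Z$ is a smooth gradient field, and $H_\varrho=(\operatorname{div}Z)\mathbb I-\nabla Z$ is symmetric and divergence-free. Its trace $2\operatorname{div}Z$ has integral zero.

The radial eigenvalue of $H_\varrho$ is $2G/s^2$, and the tangential one is $G'/s$. For $s\le d$ both are at least $2/(s^2+\varrho^2)$. For $d\le s\le2d$ both are $O(d^{-2}\log\lambda)$, while $\phi_{3d}\gtrsim d^{-3}$. ∎

### 3.2. Temporal building blocks

Divide $J$ into $\lambda^{12}$ equal *periods* $J_n=[t_n,t_{n+1}]$. Divide each period into $2N$ equal *slots*, of length $\tau=|J|\lambda^{-40}/2$.

Fix smooth functions $\eta,\zeta,g:[0,1]\to[0,1]$ as follows:

* $\eta$ is supported in $(0,1)$ and equals $1$ on $[\frac1{10},\frac9{10}]$;
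* $\zeta$ is supported in $(\frac1{10},\frac9{10})$ and equals $1$ on $[\frac14,\frac34]$;
* $g$ is supported in $(\frac14,\frac34)$ and equals $1$ on $[\frac13,\frac23]$.

Put
$$
h(s)=g(s)\sin(\lambda^2s),\qquad a(s)=\frac{h'(s)^2}{\|h'\|_\infty^2}=g^2\cos^2(\lambda^2s)+O(\lambda^{-2}).
$$
Then $0\le a\le1$, and $\int_0^1a\ge\frac17$ for large $\lambda$.

In the period $J_n$ we use the sites given by Lemma 3.1 at time $t_n$. On the $j$-th slot, $j\le N$, let $s\in[0,1]$ be the rescaled time, and regard $a$ and $\eta$ as functions of $t$. The centre, radius and mass of the droplet are
$$
X(t)=x_j+\lambda^{-1}h(s)\xi_j,\qquad \varrho(t)=d\,(\varrho_0/d)^{\zeta(s)},\qquad M=\frac{D(t_n)\lambda^2\tau^2}{2\|h'\|_\infty^2}.
$$
On the second half of $J_n$ we define $X,\varrho,a,\eta$ by even reflection about the midpoint. On a slot with direction $\xi_j$ we then have
$$
M\dot X\otimes\dot X=\tfrac12aD(t_n)\,\xi_j\otimes\xi_j, \tag{3.1}
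$$
$$
M\approx\lambda^{-82},\qquad|\dot X|\lesssim\lambda^{41},\qquad M|\ddot X|\lesssim\lambda,\qquad |\partial_t^i\log\varrho|\lessapprox\tau^{-i},\qquad M\tau^{-2}\lesssim\lambda^{-2}. \tag{3.2}
$$

At each time the droplet is in one of two phases. In the *moving phase*, $\varrho=\varrho_0$ is constant. In the *resting phase*, $X$ is constant. Near the ends of each slot, $X$ is constant, $\varrho=d$ and $a=\eta=0$.

### 3.3. Density and momentum perturbations

Let $y=x-X(t)$. The principal part, its velocity and the mass corrector are
$$
z^{(p)}=M\phi_\varrho(y),\qquad V=\dot X+\frac{\dot\varrho}{\varrho}\,y,\qquad z^{(c)}=-M\phi_d(y).
$$
In each slot, both $(z^{(p)},z^{(p)}V)$ and $(z^{(c)},z^{(c)}\dot X)$ satisfy the continuity equation. Their sum vanishes near the ends of the slots, so it is smooth although $X$ jumps there.

Next define
$$
\Pi=C_0\lambda^{3/2}\eta\,d\log\lambda\;\phi_{3d}(y)\,\mathbb I,\qquad K=M\phi_d(y)\dot X\otimes\dot X+\Pi,\qquad 
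\bar R_n=\frac{2\int_{J_n}K\,dt}{\int_{J_n}a\,dt}.
$$
Apply Lemma 3.1 with $\vartheta=h(s)$ and integrate in $s$. By (3.1) and $\lambda^{3/2}d\log\lambda\to0$,
$$
\bar R_n(x)=R(t,x)+o(1)\qquad(t\in J_n). \tag{3.3}
$$

The tensor $\Xi=K-\frac12a\bar R_n$ has zero mean over $J_n$. It is even about the midpoint and vanishes near the endpoints. Therefore
$$\Theta(t)=\int_{t_n}^t(t-t')\,\Xi(t')\,dt'$$
also vanishes near both endpoints. The temporal correctors are
$$
z^{(o)}=\operatorname{div}\operatorname{div}\Theta,\qquad w^{(o)}=-\operatorname{div}\partial_t\Theta .
$$
They satisfy $\partial_tz^{(o)}+\operatorname{div}w^{(o)}=0$ and $\partial_tw^{(o)}=-\operatorname{div}\Xi$.

Finally, set
$$
\tilde\rho=\rho+z^{(c)}+z^{(o)},\qquad \tilde m=m+z^{(c)}\dot X+w^{(o)},
$$
$$
\rho'=\tilde\rho+z^{(p)},\qquad m'=\tilde m+z^{(p)}V .
$$
The pair $(\rho',m')$ solves the continuity equation. It differs from $(\rho,m)$ by smooth functions supported in $J$.

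### 3.4. Estimates of perturbations

We have $\|\Xi\|_{C^j_x}\lesssim\lambda^{6+2j}$ and $|J_n|\approx\lambda^{-12}$. Together with (3.2), this gives
$$
\|\tilde\rho-\rho\|_{C^1_x}+\|\tilde m-m\|_{C^1_x}\lesssim\lambda^{-2}. \tag{3.4}
$$
In particular $\rho'\ge\tilde\rho\gtrsim1$. With $\tilde u=\tilde m/\tilde\rho$ and $\theta=z^{(p)}/\rho'$, we have the identities
$$
u'-\tilde u=\theta(V-\tilde u),\qquad 
\rho'u'\otimes u'=\tilde\rho\,\tilde u\otimes\tilde u+z^{(p)}V\otimes V-\tilde\rho\,\theta\,(V-\tilde u)\otimes(V-\tilde u). \tag{3.5}
$$

**Proposition 3.3.** *We have $\|u'-\tilde u\|_{H^1}^2\lessapprox\lambda^{-1}$ and*
$$
|\nabla(u'-\tilde u)|+\big|\rho'u'\otimes u'-\tilde\rho\,\tilde u\otimes\tilde u-z^{(p)}\dot X\otimes\dot X\big|+|P(\rho')-P(\tilde\rho)|
\lesssim\lambda^{29/20}\varrho^{-2}\mathbf 1_{|y|\le\varrho}. \tag{3.6}
$$

*Proof.* Let $\omega=\min\{1,M\varrho^{-3}\}$. We have
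$$
\theta\lesssim\min\{1,z^{(p)}\},\qquad \nabla\theta=\theta(1-\theta)\nabla\log(z^{(p)}/\tilde\rho),\qquad |\nabla\log\phi|\lesssim1+\log^2\phi .
$$
For every $A>0$,
$$\min\{1,A\phi\}(1+\log^2\phi)\lesssim\min\{1,A\}\log^2(2+A).$$
Taking $A=M\varrho^{-3}\lesssim\lambda^{167}$, we obtain $\theta+\varrho|\nabla\theta|\lessapprox\omega$.

Let $L$ be the supremum of $|V-\tilde u|+\varrho|\nabla(V-\tilde u)|$ over $|y|\le\varrho$. In the moving phase, $\varrho L^2\lesssim\lambda^{-83+82}$. In the resting phase, $L\lessapprox1+\varrho/\tau$, so $\varrho\omega L^2\lessapprox d+M\tau^{-2}$. In both phases,
$$\varrho\,\omega L^2\lessapprox\lambda^{-1}.$$
By (3.5), $|u'-\tilde u|+\varrho|\nabla(u'-\tilde u)|\lessapprox\omega L$. This gives the $H^1$ bound, and also
$$\varrho^2|\nabla(u'-\tilde u)|+\varrho^2\theta|V-\tilde u|^2\lessapprox1.$$

The tensor $z^{(p)}(V\otimes V-\dot X\otimes\dot X)$ vanishes in the moving phase. In the resting phase its size is $\lessapprox M\tau^{-2}\varrho^{-1}$. For the pressure,
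$$
\varrho^2|P(\rho')-P(\tilde\rho)|\lesssim1+M^\gamma\varrho_0^{2-3\gamma}\lesssim\lambda^{1+167(\gamma-1)}\le\lambda^{29/20}.\qquad∎
$$

## 4. Reynolds stress

### 4.1. Decomposition of the Reynolds stress

Let $\psi$ be the decaying radial solution of $\Delta\psi=\phi_\varrho-\phi_d$ in $\mathbb R^3$. By Newton's theorem, $\nabla\psi$ is supported in $|y|\le d$ and $|\nabla\psi|\lesssim(|y|^2+\varrho^2)^{-1}$. Let $\Phi$ be the radial function supported in $|y|\le1$ with $\nabla\Phi=y\phi$. Define
$$
B=M\big(\ddot X\otimes\nabla\psi+\nabla\psi\otimes\ddot X-(\ddot X\cdot\nabla\psi)\mathbb I\big)+\partial_t\big(M\dot\varrho\,\varrho^{-2}\Phi(y/\varrho)\big)\mathbb I .
$$
The divergence of the first term is $M\ddot X(\phi_\varrho-\phi_d)$. That of the second is $\partial_t(z^{(p)}\dot\varrho\,y/\varrho)$. Hence
$$
\partial_t\big(z^{(p)}V+z^{(c)}\dot X\big)=\operatorname{div}\big(B-(z^{(p)}+z^{(c)})\dot X\otimes\dot X\big).
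$$
Adding $\partial_tw^{(o)}=-\operatorname{div}\Xi$ gives
$$
\partial_t(m'-m)=\operatorname{div}\big(B-z^{(p)}\dot X\otimes\dot X-\Pi+\tfrac12a\bar R_n\big).
$$
Since $\operatorname{div}H_\varrho=0$, system (2.1) holds for $(\rho',m',R')$ with
$$
R'=R-\tfrac12a\bar R_n+\big(\Pi+\lambda^{3/2}\eta H_\varrho(y)\big)+R_{\rm err},
$$
$$
R_{\rm err}=\mathbb F(\rho,m)-\mathbb F(\rho',m')+z^{(p)}\dot X\otimes\dot X-B .
$$
The tensor $R'$ is symmetric and $C^1$, and it equals $R$ near the endpoints of $J$.

### 4.2. Verification of positivity

By (3.2), $|B|\lessapprox\lambda(|y|^2+\varrho^2)^{-1}\mathbf 1_{|y|\le d}$. Where $\eta<1$, we have $B=0$, $\dot X=0$ and $(\rho',m')=(\rho+z^{(o)},m+w^{(o)})$. Thus (3.4) and (3.6) give
$$
|R_{\rm err}|\le o(1)+C\lambda^{29/20}\,\eta\,\frac{\mathbf 1_{|y|\le d}}{|y|^2+\varrho^2}. \tag{4.1}
$$
By Lemma 3.2, the tensor $\Pi+\lambda^{3/2}\eta H_\varrho$ dominates the last term for large $\lambda$. Using (3.3) and $a\le1$, we conclude that
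$$R'\ge\tfrac12R-o(1)\,\mathbb I>0\quad\text{on }J\times\mathbb T^3 .$$

### 4.3. Verification of the inductive estimates

The right sides of (3.6) and (4.1) tend to zero in $L^1_x$, because $\lambda^{29/20}d\to0$. The same is true of $\Pi$, $(z^{(p)})^\gamma$ and $z^{(p)}V$. With (3.4) and Proposition 3.3, this proves (2.3) for large $\lambda$. By (3.1) and (3.3), it also gives
$$
E'=E+\tfrac14aD+o(1),\qquad \int\operatorname{tr}R'\,dx=D-\tfrac12aD+o(1).
$$
The first estimate in (2.4) follows. So does (2.5), since $\int_JaD\ge\frac17\int_JD-o(1)$.

Outside the ball $|y|\le\varrho$ we have $\sqrt{\rho'}u'-\sqrt\rho\,u=o(1)$. Over that ball, $\rho|u|^2$ has integral $o(1)$ and $\rho'|u'|^2$ has integral $\frac12aD+o(1)$. Since $D\gtrsim1$ on $J$, the second estimate in (2.4) follows. This proves Theorem 2.1. ∎

## 5. Implosion

### 5.1. Proof of Lemma 2.3

Let $w=-U/\xi$ and $s=\alpha\bar S/\xi>0$, and let a prime denote $\xi\,d/d\xi$. With $\Delta=(1-w)^2-s^2$, the profile equations are (see also [24, Section 1])
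$$
\Delta w'=-w(1-w)(r-w)+s^2(3w-b), \tag{5.1}
$$
$$
\Delta\,(s'/s+1)=\alpha(1-w)(2w-b)-\alpha(r-1)w. \tag{5.2}
$$
Put $h=(1+r-b)/2$, which tends to zero as $\gamma\downarrow1$.

The sum $w+s$ tends to $+\infty$ as $\xi\to0$ and to $0$ as $\xi\to\infty$. Let $\xi_0$ be the largest point where $w+s=1$. Beyond $\xi_0$ we have $w+s<1$ and $\Delta>0$. At $\xi_0$ the right side of (5.1) vanishes, which gives $2s^2-2hs+r-1=0$. Hence $s(\xi_0)<h$ and $w(\xi_0)>\frac12$.

Let $\xi_1>\xi_0$ be the first point where $w=\frac12$. If $s\ge h$ at a point of $(\xi_0,\xi_1]$, then $0<w<1-h<b/2$ there, and (5.2) gives $s'<0$. Therefore $s(\xi_1)\le h$, that is, $w/s\ge1/(2h)$ at $\xi_1$.

Now let $\xi\ge\xi_1$. As long as $w\le\frac12$ and $w/s\ge1/(4h)$, and if $h$ is small, we have $\frac15\le\Delta\le1$ and $w'\le-w/5$. Moreover,
$$
\Delta\big(\log(w/s)\big)'=s^2(2-b/w)-\alpha w(3-r-2w)\ge-(32h^2+2\alpha)w .
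$$
Since $\int w\,d\xi/\xi\le\frac52$, the function $\log(w/s)$ decreases by at most $\frac{25}2(32h^2+2\alpha)$. This is less than $\log2$ for $\gamma$ near $1$. The two conditions therefore persist for all $\xi\geq\xi_1$, and
$$u_1/c_1=\lim_{\xi\to\infty}w/s\ge1/(4h).\qquad∎$$

### 5.2. The perturbation equation

For $V=(u,\sigma)$, system (1.1) reads
$$
\partial_tV+A_i(V)\partial_iV=(\rho^{-1}\mathcal Lu,0),\qquad A_i(V)(u',\sigma')=u_i(u',\sigma')+c\,(\sigma'e_i,u'_i).
$$
The matrices $A_i(V)$ are symmetric and linear in $V$. Let
$$V_a=(u_a,\sigma_a)=\chi(|x|)V_E+(1-\chi(|x|))(0,1).$$
Then $\sigma_a\approx\mu^{1-r}$ and $|\nabla^jV_a|\lesssim\mu^{1-r-j}$. The perturbation $v=(v_u,v_\sigma)=V-V_a$ satisfies
$$
\partial_tv+A_i(V_a+v)\partial_iv+A_i(v)\partial_iV_a=F:=(\rho^{-1}\mathcal Lu,0)+F_a. \tag{5.3}
$$
Here $F_a$ is supported in $1\le|x|\le2$ and has bounded derivatives.

With $\omega=\frac52+\beta-r$, define
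$$
\|v\|_j=\|\mu^{j-\omega}\nabla^jv\|_{L^2},\qquad [v]_j=\|\mu^{j-\omega-r/2}\nabla^jv\|_{L^2},\qquad \mathcal N=\|v\|_0+\|v\|_K .
$$
The integer $K\ge13$ is fixed below. Note that $|\nabla\mu|\lesssim1$ and $|\partial_t\mu|\lesssim\mu^{1-r}$.

Interpolation on balls of radius comparable to $\mu$ gives $\|v\|_j\le\epsilon\|v\|_K+C_\epsilon\|v\|_0$ for $j<K$, and the same for $[v]_j$. The Sobolev inequality on these balls gives
$$
|\nabla^jv|\lesssim\mathcal N\mu^{1-r+\beta-j}\qquad(j\le K-2). \tag{5.4}
$$
These bounds are uniform in $t$. We work under the assumption $\mathcal N\le\epsilon_1$, where $\epsilon_1$ is chosen small after $K$. In particular $|v|+\mu|\nabla v|\le\sigma_a/2$ and $\rho\approx\mu^{-b}$.

We also use self-similar variables, defined by
$$e^{-s}=|t|^{1/r},\qquad y=e^sx,\qquad v=r^{-1}|t|^{1/r-1}\hat v(s,y).$$
On every fixed ball $B_M$, and for large $s$,
$$
\|\hat v\|_{H^K(B_M)}\lesssim e^{-\beta s}\mathcal N. \tag{5.5}
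$$

**The estimate of order zero.** Let $z=|t|\mu^{-r}\in[0,1]$ and $W_0=\mu^{-\omega}e^{Az}$. Since $\partial_tz+(|u|+c)|\nabla z|\le(-1+Cz)\mu^{-r}$, equation (5.3) gives
$$
\frac12\frac d{dt}\int W_0^2|v|^2\le\int(C_1-A+C_1Az)\mu^{-r}W_0^2|v|^2+\int W_0^2\,v\cdot F,
$$
where $C_1$ depends only on $V_a$. Fix $A=C_1+2$. The bracket is then at most $-1$ outside a region $|y|\le M$, with $M$ independent of $K$. Consequently
$$
\frac d{dt}\int W_0^2|v|^2+c'[v]_0^2\le C|t|^{-1}e^{2\beta s}\|\hat v\|^2_{L^2(B_M)}+2\int W_0^2\,v\cdot F. \tag{5.6}
$$
We enlarge $M$ so that $M\,\mathrm{Id}+A_i(\bar V)y_i/M\ge2\,\mathrm{Id}$ on $|y|=M$.

**The leading commutator.** Let $V_\circ=(u_\circ,\sigma_\circ)$ be a background field, and put $c_\circ=\alpha\sigma_\circ$. Apply $\nabla^n$ to $A_i(V_\circ)\partial_iv$ and pair the result with $\nabla^nv$. The terms with exactly one derivative on $V_\circ$ add up to $n\,\mathcal C$, where
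$$
\mathcal C=\sum\Big(\partial_ju_{\circ,i}\,\partial_jv'\cdot\partial_iv'+\partial_jc_\circ\,\big(\partial_ju'\cdot\nabla\sigma'+\partial_j\sigma'\operatorname{div}u'\big)\Big).
$$
The sum runs over the components $v'=(u',\sigma')$ of $\nabla^{n-1}v$. The difference $\partial_j\sigma'\operatorname{div}u'-\partial_ju'\cdot\nabla\sigma'$ is a divergence. Thus, with $\Gamma(V_\circ)=|\nabla c_\circ|-\lambda_{\min}(\operatorname{sym}\nabla u_\circ)$,
$$
-\mathcal C\le\Gamma(V_\circ)|\nabla^nv|^2-\sum\partial_jc_\circ\,\big(\partial_j(\sigma'\operatorname{div}u')-\partial_i(\sigma'\partial_ju_i')\big). \tag{5.7}
$$
After an integration by parts, the last sum contains only products of $\nabla^{n-1}v$ with $\nabla^nv$. Condition (2.7) says that $\Gamma(\bar V)\le1-\eta_0$.

### 5.3. The linearized operator

On $B_M$ consider
$$\mathbf Lv=-(r-1)v-y\cdot\nabla v-A_i(\bar V)\partial_iv-A_i(v)\partial_i\bar V.$$
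All characteristics leave the ball. Extend the data to $\mathbb R^3$, solve the symmetric hyperbolic system there, and restrict to $B_M$. By the $L^2$ estimate, the result does not depend on the extension. This defines a strongly continuous semigroup $e^{s\mathbf L}$ on each $H^n(B_M)$, and Duhamel's formula holds without boundary conditions.

The term $y\cdot\nabla$ contributes $-n|\nabla^nv|^2$ to the energy identity of order $n$. Hence (5.7) gives, for smooth solutions of $\partial_sv=\mathbf Lv$,
$$
\begin{aligned}
\frac12\frac d{ds}\|\nabla^nv\|_{L^2}^2\le{}&(C-n\eta_0)\|\nabla^nv\|_{L^2}^2+C_n\|v\|_{H^{n-1}}\|v\|_{H^n}\\
&+\int_{\partial B_M}\big(C_n|\nabla^{n-1}v||\nabla^nv|-|\nabla^nv|^2\big),
\end{aligned}
$$
with $C$ independent of $n$. Fix $n$ large. By the Young, trace and interpolation inequalities, the right side is at most $-\|\nabla^nv\|_{L^2}^2+C\|v\|_{L^2}^2$. For the norm $\|v\|_{H^n}=\|\nabla^nv\|_{L^2}+\|v\|_{L^2}$, we get
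$$
\|e^{s\mathbf L}v\|_{H^n}\le e^{-s}\|v\|_{H^n}+C(s)\|v\|_{L^2}.
$$
Since $H^n\subset L^2$ is compact, the essential spectral radius of $e^{\mathbf L}$ is at most $e^{-1}$, by [16].

Choose $\beta'\in(\beta,2\beta)$ so that $e^{\mathbf L}$ has no spectrum of modulus $e^{-\beta'}$. We obtain an invariant splitting $H^n=X_+\oplus X_-$, with projections $P_\pm$ and $\dim X_+<\infty$. For some $\epsilon'>0$ and a suitable scalar product on $X_+$,
$$
\|e^{s\mathbf L}P_-\|\lesssim e^{-(\beta'+\epsilon')s},\qquad \langle\mathbf Lv,v\rangle\ge(\epsilon'-\beta')|v|^2\quad(v\in X_+). \tag{5.8}
$$

### 5.4. The estimate of top order

Let $\Lambda=(|t|+\epsilon_0\mu^r)^{1/r}$. For small $|t|$, (2.7) gives
$$\Gamma(V_a)\le\min\Big\{\frac{1-\eta_0}{r|t|},\,C\mu^{-r}\Big\}.$$
Therefore, for a small fixed $\epsilon_0$,
$$
\Lambda^r\Big(\partial_t\log\Lambda+(|u_a|+\alpha\sigma_a)|\nabla\log\Lambda|+\Gamma(V_a)\Big)\le-\frac1r+\frac{1-\eta_0}r+C\epsilon_0\le-\frac{\eta_0}{2r}. \tag{5.9}
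$$

Put $W=\Lambda^K\mu^{-\omega}$. Apply $\nabla^K$ to (5.3) and test with $W^2\nabla^Kv$. By (5.7) and (5.9), the linear terms of top order contribute at most
$$\int(C-c'K)\mu^{-r}W^2|\nabla^Kv|^2,$$
with $C$ and $c'>0$ independent of $K$. Fix $K\ge\max\{13,n+2\}$ so that $C-c'K\le-1$.

The other linear terms are bounded by $C[v]_K\sum_{j<K}[v]_j$. In a product of derivatives of $v$ of total order at most $K+2$, at most one factor has order above $K-2$. The other factors are controlled by (5.4). Hence the terms coming from $A_i(v)\partial_iv$ are bounded by $C\epsilon_1\sum_{j\le K}[v]_j^2$.

It remains to treat $F$. We split $\mathcal Lu=\mathcal Lv_u+\mathcal Lu_a$ and use $\rho^{-1}\approx\mu^{2-r+\delta}$. After an integration by parts, $\rho^{-1}\mathcal L\nabla^Kv_u$ produces the term $-\nu^s\int W^2\rho^{-1}|\nabla^{K+1}v_u|^2$ and a non-positive divergence term. By Young's inequality, the first of these absorbs all other occurrences of $\nabla^{K+1}v_u$. What remains, both here and in the last term of (5.6), is bounded by a constant times
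$$
\sum_{j\le K}\int\mu^{\delta-r+2j-2\omega}|\nabla^jv|^2+\big([v]_0+[v]_K\big)\Big(\int\mu^{-3-r+2(\delta-\beta)}dx\Big)^{1/2}.
$$
We have $\mu^{\delta-r}\le\epsilon\mu^{-r}+C_\epsilon$ and $\delta\ge2\beta$. So for every $\epsilon>0$ this expression is at most
$$\epsilon\big([v]_0^2+[v]_K^2\big)+C_\epsilon\mathcal N^2+C_\epsilon|t|^{-1}e^{-2\beta s}.$$

For small $\epsilon_1$, interpolation now gives
$$
\frac d{dt}\int W^2|\nabla^Kv|^2+c'[v]_K^2\le C[v]_0^2+C\mathcal N^2+C|t|^{-1}e^{-2\beta s}.
$$
Add a large multiple of (5.6), and then take $\epsilon$ small in the bound for its last term. We obtain a functional $\mathcal H\approx\mathcal N^2$ such that
$$
\frac{d\mathcal H}{dt}\le C\mathcal H+C|t|^{-1}\Big(e^{-2\beta s}+e^{2\beta s}\|\hat v\|_{L^2(B_M)}^2\Big). \tag{5.10}
$$

### 5.5. Proof of Proposition 2.4

We use the classical local theory for (1.1); see, for example, [23]. Smooth data with positive density give a smooth solution. It depends continuously on the data, and it persists while its $H^K$ norm is bounded and its density is bounded below.

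Smooth functions are dense in $H^n(B_M)$. Hence there is a linear map $\mathbf I:X_+\to C_c^\infty(\mathbb R^3)$ with $P_+(\mathbf I\zeta|_{B_M})=\zeta$. For large $s_0$ and $|\zeta|\le e^{-\beta's_0}$, start from $\hat v(s_0)=\mathbf I\zeta$. Then $\mathcal N\lesssim e^{-(\beta'-\beta)s_0}$ initially. Follow the solution as long as
$$
\mathcal N\le\epsilon_1,\qquad |P_+\hat v(s)|\le e^{-\beta's}. \tag{5.11}
$$

On $B_M$ we have $\partial_s\hat v=\mathbf L\hat v+\hat F$. Here $\hat F$ consists of $-A_i(\hat v)\partial_i\hat v$ and the viscous term, which carries the factor $e^{-\delta s}$. By (5.5), $\|\hat F\|_{H^n(B_M)}\lesssim e^{-2\beta s}$.

Duhamel's formula and (5.8) give $\|\hat v\|_{H^n(B_M)}\lesssim e^{-\beta's}$. Inserting this in (5.10), with $dt/|t|=r\,ds$, yields $\mathcal N\lesssim e^{-(\beta'-\beta)s_0}$. For large $s_0$, the first inequality in (5.11) thus stays strict.

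When equality holds in the second, (5.8) gives
$$\frac d{ds}\big(e^{2\beta's}|P_+\hat v|^2\big)\ge2\epsilon'-Ce^{(\beta'-2\beta)s}>0 .$$
Suppose that every solution left the region (5.11) at a finite time $s(\zeta)$. By this transversality, $\zeta\mapsto e^{\beta'(s(\zeta)-s_0)}P_+\hat v(s(\zeta))$ would be a continuous retraction of a ball onto its boundary. This is impossible, so some solution satisfies (5.11) for all $s\ge s_0$. If $X_+=\{0\}$, the choice $\zeta=0$ does so directly.

For this solution, $\rho\approx\mu^{-b}$ and (5.4) hold on $[-T_*,0)$, where $T_*=e^{-rs_0}$. The equation bounds $\partial_tV$ away from the origin. Hence $V$ converges in $C^{10}_{\rm loc}(\mathbb T^3\setminus\{0\})$ as $t\uparrow0$, and (5.4) gives (2.10). Finally,
$$
\rho^\gamma+\rho|u|^2\lesssim|x|^{k-3},\qquad |u|^2+|\nabla u|^2\lesssim|x|^{-2r}. \tag{5.12}
$$
Both bounds are integrable by (2.8). So (2.9) follows by dominated convergence. ∎

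## 6. Continuation beyond the implosion time

We describe solutions of the continuity equation by a vector potential $Y$, with $\rho=\operatorname{div}Y$ and $m=-\partial_tY$. The Euler and Navier–Stokes residuals are
$$
\mathsf N_0[Y]=\partial_tm+\operatorname{div}(m\otimes m/\rho)+\nabla P(\rho),\qquad \mathsf N[Y]=\mathsf N_0[Y]-\mathcal L(m/\rho).
$$
In this section $t>0$ and $z=t|x|^{-r}$. Homogeneity refers to the scaling $(t,x)\mapsto(\theta^rt,\theta x)$. On $\mathbb R^3$ we take $\mu=t^{1/r}+|x|$.

Let $Y^H=\sum_{i\le3}t^iY_i^H$ be the cubic polynomial determined by
$$
Y^H_0=\frac{\rho^H_*x}{3-b},\qquad Y_1^H=-\rho_*^Hu_*^H,\qquad \mathsf N_0[Y^H]=O(t^2)\ \text{ for }x\ne0 .
$$
It is radial and homogeneous of degree $1-b$.

### 6.1. A self-similar flow that stops the inflow

**Lemma 6.1.** *For $\gamma$ close to $1$ there are a radial field $Y^S$ and a radial function $\varpi$, smooth on $(0,\infty)\times\mathbb R^3$ and homogeneous of degrees $1-b$ and $k-3$, such that*
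$$
\mathsf N_0[Y^S]+\nabla\varpi=0,\qquad \operatorname{div}Y^S\approx\mu^{-b},\qquad \varpi\approx t^p\mu^{k-3-rp}, \tag{6.1}
$$
$$
|\partial_t^i\nabla^j(Y^S-Y^H)|\lesssim_{i,j}z^{2+p}\,t^{-i}|x|^{1-b-j}\qquad(z\le1). \tag{6.2}
$$
*The associated velocity $u^S$ satisfies*
$$
\frac32\int_{\mathbb R^3}\varpi\,dx+\int_0^t\!\!\int_{\mathbb R^3}\varpi\operatorname{div}u^S\,dx\,dt'=-c_2t^\kappa\quad\text{with }c_2>0. \tag{6.3}
$$

*Proof.* After rescaling time and density, we may take $c_1=u_1=1$ and replace $P$ by $\epsilon P$, where $\epsilon$ is the original value of $(c_1/u_1)^2$. The problem then depends only on $(\epsilon,r,b)$, since $\gamma=1+2(r-1)/b$. By Lemma 2.3, these parameters tend to $(0,1,2)$ as $\gamma\downarrow1$.

*Step 1: the limiting parameters.* Here $k=\kappa=1$ and $Y^H=(|x|+t)x/|x|^3$. Let $\xi=|x|/t$. Given a radial velocity $U(\xi)<\xi$, define $G$ and $Q$ by
$$
\frac{G'}G=\frac1{\xi-U},\qquad \lim_{\xi\to\infty}\frac G{\xi+1}=1,\qquad Q(\xi)=-\int_\xi^\infty G(s)U'(s)\frac{ds}{s^2}.
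$$
The potential $Y^S=tG(\xi)x/|x|^3$ has density $G'/|x|^2$ and radial velocity $U$. The radial component of its residual is $-GU'/(t|x|^2)$. Hence the equation in (6.1) holds with $\varpi=t^{-2}Q(\xi)$. After integration by parts, the left side of (6.3) equals $-2\pi tI$, where
$$
I=\int_0^\infty(\xi+2U)\,G\,U'\,d\xi .
$$

For small $\theta>0$, choose a smooth $U$ such that:

* $U=\frac23\xi$ on $[0,\frac12-\theta]$, and $0\le U'\le\frac23$ on $[\frac12-\theta,\frac12]$;
* $U'<0$ on $(\frac12,\infty)$, and $U=-1+\theta\xi^{-1-p}$ on $[\frac12+\theta,\infty)$.

Since $p>1$, all the integrals above converge and the boundary terms vanish. Let $G_0=12\xi^3$ for $\xi\le\frac12$ and $G_0=\xi+1$ for $\xi\ge\frac12$. As $\theta\to0$, we have $G/G_0\to1$ uniformly. Therefore
$$
I\ \longrightarrow\ \int_0^{1/2}\frac{56}3\xi^4\,d\xi+\frac32\int_{1/3}^{-1}\Big(\frac12+2U\Big)dU=\frac7{60}+\frac13>0 .
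$$
In the same limit, $Q\to7+4\xi^2$ uniformly on $[0,\frac12]$. On $[\frac12,\infty)$ we have $Q>0$, because $U$ is strictly decreasing there. At infinity, $Q\approx\xi^{-2-p}$.

Fix $\theta\le\frac16$ so small that $I>0$ and $Q>0$. We can write $Y^S=|x|^{-2}F_0(z)x$ with $F_0(z)=zG(1/z)$. Then $F_0=Az^{-2}$ for $z\ge3$, with $A>0$. In particular $Y^S$ and $\varpi$ are smooth at $x=0$. The equation for $G$ shows that $f_0=F_0-1-z$ satisfies
$$|(z\partial_z)^jf_0|\lesssim_j z^{2+p}\qquad(z\le1).$$
This proves the lemma for the limiting parameters.

*Step 2: nearby parameters.* Now $o(1)$ refers to the limit $(\epsilon,r,b)\to(0,1,2)$. A potential $Y=|x|^{-b}F(z)x$ has density $|x|^{-b}\varrho$, where $\varrho=(3-b)F-rzF'$. The radial component of its residual is $|x|^{k-4}n[F](z)$, where
$$
n[F]=-F''+(k-1-rz\partial_z)\frac{(F')^2}\varrho+\epsilon\,(k-3-rz\partial_z)P(\varrho). \tag{6.4}
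$$
The cubic polynomial $F^H$ corresponding to $Y^H$ depends smoothly on the parameters and tends to $1+z$. Since $n[F^H]$ vanishes to second order at $z=0$, we have $n[F^H]=o(1)z^2$ on $[0,1]$.

Define $Y^S$ by
$$
F=\chi(z/3)\,(F^H+f_0)+(1-\chi(z/3))\,Az^{-b/r}.
$$
Then (6.2) holds, and $Y^S=At^{-b/r}x$ for $z\ge6$. At $t=1$ this potential converges in $C^\infty_{\rm loc}(\mathbb R^3)$ to that of Step 1. Also, $\varrho$ converges uniformly on $[0,6]$ to a positive function. Hence $\operatorname{div}Y^S\approx\mu^{-b}$.

The last two terms of (6.4) are smooth functions of $z,F,F',zF''$ and the parameters. On $(0,1]$ we can therefore write
$$n[F]=n[F^H]-f_0''+\Psi\cdot(f_0,f_0',zf_0''),$$
where $\Psi$ converges uniformly as the parameters converge. Thus $n[F]$ differs from its limit by $o(1)z^p$. That limit is $-\xi GU'$ at $\xi=1/z$, which is comparable to $z^p$ on $(0,1]$.

Let $\varpi$ be the integral of the radial residual from $|x|$ to infinity. Then $\varpi(1,x)\approx|x|^{k-3-rp}$ for $|x|\ge1$, uniformly in the parameters. Moreover $\varpi(1,\cdot)\to Q>0$ locally uniformly. This proves (6.1).

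By homogeneity, the left side of (6.3) is a constant times $t^\kappa$. Since $k-3-rp\to-3-\frac18$, dominated convergence shows that this constant tends to $-2\pi I<0$. ∎

From now on $\gamma$ is fixed.

### 6.2. Gluing to the final state

On $0<|x|<3$, let $Y^T=\sum_{i\le3}t^iY^T_i$ be determined by
$$
Y_0^T=x\int_0^1\rho_*(sx)s^2\,ds,\qquad Y_1^T=-m_*,\qquad \mathsf N[Y^T]=O(t^2).
$$
We have $\operatorname{div}Y_0^T=\rho_*$. The density and momentum of $Y^T$ are therefore local expressions in $(\rho_*,m_*)$, defined on all of $\mathbb T^3\setminus\{0\}$.

Put $Z=Y^T-Y^H=\sum_it^iZ_i$ and $W=Y^S-Y^H$. Since $\delta\ge\beta$, (2.10) gives
$$
|\nabla^jZ_i|\lesssim|x|^{1-b-ri+\beta-j}\qquad(i\le3,\ j\le6). \tag{6.5}
$$
For small $t>0$ define
$$
Y=Y^T+\chi(|x|)\,W-\chi(|x|t^{-1/r})\,Z .
$$
This equals $Y^S$ for $|x|\le t^{1/r}$ and $Y^T$ for $|x|\ge2$. It defines a $C^5$ solution $(\rho,m)$ of the continuity equation on $(0,T_1]\times\mathbb T^3$, which is smooth in $t$. For $|x|\le2$,
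$$
|\partial_t^i\nabla^j(Y-Y^S)|\lesssim\mu^{1-b+\beta-ri-j}\qquad(i\le2,\ j\le4). \tag{6.6}
$$

Away from the origin, $(\rho,m)\to(\rho_*,m_*)$ in $C^2_{\rm loc}$ as $t\downarrow0$. Near the origin, the relative error in (6.6) is small. For small $T_1$ it follows that
$$
\rho\approx\mu^{-b},\qquad |u|+\mu|\nabla u|\lesssim\mu^{1-r},\qquad |\nabla(u-u^S)|\lesssim\mu^{\beta-r}\ \ (|x|\le2). \tag{6.7}
$$
In particular (5.12) holds, and so does (2.9) as $t\downarrow0$.

**Lemma 6.2.** *Let $\vartheta=k-rp+\beta\in(0,\beta)$. The error $f=\mathsf N[Y]+\nabla(\chi(|x|)\varpi)$ satisfies $|f|\lesssim t^p\mu^{\vartheta-4}$.*

*Proof.* Fix small constants $z_0$ and $x_0$, and then take $T_1$ small.

If $z\ge z_0$, then $\mu\approx t^{1/r}$ and the claim reads $|f|\lesssim\mu^{k-4+\beta}$. This follows from (6.1) and (6.6), since the viscous term is $O(\mu^{k-4+\delta})$.

If $|x|\ge x_0$, then $\mathsf N[Y^T]=O(t^2)$. By (6.1) and (6.2), the terms containing $W$ or $\varpi$ are $O(t^p)$.

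If $z\le z_0$ and $|x|\le x_0$, then $Y=Y^T+W$ and
$$
f=\big(\mathsf N[Y^T]-\mathsf N_0[Y^H]\big)+\big(\mathsf N[Y^T+W]-\mathsf N[Y^T]-\mathsf N_0[Y^H+W]+\mathsf N_0[Y^H]\big).
$$
In this region all the potentials $Y^H+s_1Z+s_2W$, with $s_1,s_2\in[0,1]$, have density comparable to $|x|^{-b}$.

The first bracket vanishes to second order at $t=0$. By (6.5), its second time derivative is $O(|x|^{k-4-2r+\beta})$. So this bracket is $O(z^2|x|^{k-4+\beta})$.

In the second bracket the terms $\partial_t^2W$ cancel. What remains is a second difference of the Euler flux in the directions $Z$ and $W$, and a first difference of the viscous term in the direction $W$. These contain at most one time derivative of $W$. By (6.2) and (6.5), they are $O(z^{1+p}|x|^{k-4+\beta})$.

Both brackets are thus $O(z^p|x|^{k-4+\beta})$, as claimed. ∎

To invert the divergence we need $f$ to have mean zero. Let $g(t)=\int(m(t)-m_*)\,dx$. Then $g(0+)=0$, and Lemma 6.2 gives
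$$|g'|=\Big|\int f\,dx\Big|\lesssim t^{(k-1+\beta)/r}.$$
We add to $Y$ the momentum corrector
$$\Big(\int_0^tg\Big)\phi_{t^{1/r}}(x).$$
It is smooth, supported in $|x|\le t^{1/r}$, and obeys the bound in (6.6). Therefore (6.7), (2.9) and Lemma 6.2 remain valid. For the corrected potential $\int m\,dx$ is constant, so $\int f\,dx=0$.

### 6.3. Proof of Proposition 2.5

Let $\mathcal R$ be the symmetric inverse divergence of [11]. It is convolution with a kernel $\mathcal K$ on $\mathbb T^3$ satisfying $|\mathcal K|\lesssim|x|^{-2}$ and $|\nabla\mathcal K|\lesssim|x|^{-3}$. We claim that
$$
|\mathcal Rf|\lesssim t^p\mu^{\vartheta-3}. \tag{6.8}
$$
For $|x|\le t^{1/r}$ this follows by direct integration. For $|x|\ge t^{1/r}$, use the zero mean of $f$ to write
$$\mathcal Rf(x)=\int(\mathcal K(x-y)-\mathcal K(x))f(y)\,dy.$$
The part $|y|\le|x|/2$ is bounded by $Ct^p|x|^{-3}\int_{|y|\le|x|}|y|^{\vartheta-3}dy$. The rest is bounded by
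$$Ct^p\int_{|y|\ge|x|/2}\big(|x-y|^{-2}+|x|^{-2}\big)|y|^{\vartheta-4}dy.$$
Since $0<\vartheta<1$, both are $O(t^p|x|^{\vartheta-3})$. This proves (6.8).

Now define
$$
R=\chi(|x|)\,\varpi\,\mathbb I-\mathcal Rf+C_2t^p\,\mathbb I .
$$
Then $R$ is $C^1$ and (2.1) holds. By (6.1), $\varpi\approx t^p\mu^{\vartheta-3-\beta}$, so the first term dominates $\mathcal Rf$ where $\mu$ is small. Elsewhere the last term dominates it if $C_2$ is large. Hence $R>0$.

It remains to compute the energy. The last term of $R$ does no work, since $\int\operatorname{div}u=0$. By (6.1), (6.7) and (6.8),
$$
\frac12\int\operatorname{tr}R=\frac32\int_{\mathbb R^3}\varpi+O(t^p),\qquad 
\int R:\nabla u=\int_{\mathbb R^3}\varpi\operatorname{div}u^S+O\big(t^{\kappa-1+\beta/r}\big).
$$
Integrate (2.2), using $E(0+)=E_*$ and (6.3). This gives
$$
\mathcal E(t)=E_*-c_2t^\kappa+O\big(t^p+t^{\kappa+\beta/r}\big).
$$
By (2.8), $p>\kappa$. The proposition follows with $c_*=c_2/4$ and $T_1$ small. ∎

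## 7. Proof of main results

### 7.1. Proof of Theorem 1.2

We keep the blow-up time at $t=0$ and set $T=T_*+T_1$. On $[-T_*,0)$ we use the solution of Proposition 2.4. It satisfies the energy equality, so $E_*+\int_{-T_*}^0\mathcal D(u)=E_{\rm in}$. For $t\in[0,T_1]$ put
$$\tilde e(t)=e(T_*+t)-E_{\rm in}+E_*.$$

Let $(\rho_0,m_0,R_0)$ be the relaxed solution of Proposition 2.5. Since $\kappa<2$ and $T_1\le1$, we have $\mathcal E_0<\tilde e$ on $(0,T_1]$. Fix $0<\varepsilon<\frac12\inf\rho_0$.

*The iteration.* Suppose that $(\rho_q,m_q,R_q)$ is a relaxed solution with $\mathcal E_q<\tilde e$ on $(0,T_1]$, and that $(\rho_q,m_q)=(\rho_0,m_0)$ near $t=0$. Define
$$
G_q=\int_0^{T_1}\Big(\tilde e(t)-E_q(t)-\int_0^t\mathcal D(u_q)\Big)dt>0 .
$$

First add to $R_q$ the tensor $(\tilde e-\mathcal E_q)(t)\,\mathbb I/(3|\mathbb T^3|)$. This preserves (2.1) and halves $\tilde e-\mathcal E_q$. Afterwards
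$$
G_q\le\int_0^{T_1}\!\!\int\operatorname{tr}R_q\,dx\,dt\le2G_q. \tag{7.1}
$$

Next choose a compact interval $J\subset(0,T_1)$ with $\int_J\int\operatorname{tr}R_q\ge G_q/2$. Apply Theorem 2.1 with a tolerance $\varepsilon_q\le2^{-q-1}\varepsilon$, and call the result $(\rho_{q+1},m_{q+1},R_{q+1})$.

Nothing changes before $J$, and $\tilde e-\mathcal E_q$ has a positive minimum on $[\min J,T_1]$. By (2.3), the integrated dissipation changes by $O(\varepsilon_q)$. For small $\varepsilon_q$, (2.4) and (2.5) therefore give
$$
\mathcal E_{q+1}<\tilde e\ \text{ on }(0,T_1],\qquad G_{q+1}\le\tfrac{99}{100}G_q .
$$

*The limit.* By (2.3), the sequence $(\rho_q,m_q,u_q)$ converges in $C([0,T_1];L^\gamma\times L^1\times H^1)$. The limit satisfies $m=\rho u$ and $\rho\ge\frac12\inf\rho_0$, and it equals $(\rho_*,m_*,u_*)$ at $t=0$. By (2.4) and (7.1),
$$\big\|\sqrt{\rho_{q+1}}\,u_{q+1}-\sqrt{\rho_q}\,u_q\big\|_{L^2_{t,x}}^2\le2G_q .$$
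Hence $\sqrt{\rho_q}\,u_q\to\sqrt\rho\,u$ in $L^2_{t,x}$. Since $R_q>0$, (7.1) also gives $R_q\to0$ in $L^1_{t,x}$.

We can thus pass to the limit in (2.1) and in the renormalized continuity equation. By (2.9), the traces at $t=0$ agree from both sides. So the equations hold in distributions on $[-T_*,T_1)$, and (i) and (ii) follow.

*The energy.* Fatou's lemma gives $E(t)+\int_0^t\mathcal D(u)\le\tilde e(t)$ for every $t\in[0,T_1]$. The time integral of the difference is $\lim G_q=0$. Thus equality holds for almost every $t$, which is (iii). Since $e$ is non-increasing, (iii) implies the energy inequality of Definition 1.1.

*Infinitely many solutions.* The solution lies within distance $\varepsilon$ of $(\rho_0,u_0)$ in $C([0,T_1];L^\gamma\times H^1)$. It differs from $(\rho_0,u_0)$, because $E_0(t)+\int_0^t\mathcal D(u_0)<\tilde e(t)$ for all $t>0$. Letting $\varepsilon\to0$ therefore produces infinitely many distinct solutions. ∎

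### 7.2. Proof of Theorem 1.3

Take the initial datum of the smooth solution in Theorem 1.2. The choice $e\equiv E_{\rm in}$ gives infinitely many solutions with the energy equality.

The choices $e(t)=E_{\rm in}-\theta(t-T_*)_+^2$, with $0\le\theta\le c_*$, give uncountably many solutions. By (iii), solutions with different values of $\theta$ differ on every interval $(T_*,T_*+\epsilon)$. ∎
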